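\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sP}{\mathscr P}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Oo}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Large periods and sup norms of theta lifts on orthogonal groups}
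\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geqslant m\geqslant k\geqslant 1$ with $k<n$. On anisotropic $\Oo(n,m)$ we find, at bounded distance from every spectral parameter $(\nu_1,\dots,\nu_k,0,\dots,0)$, a Hecke--Maass form of sup norm $\gg\prod_{i\leqslant k}(1+|\nu_i|)^{(n-k-1)/2}$. The case $k=m$ is the lower bound of Brumley and Marshall, freed of its logarithmic loss, its parity condition and its regularity condition. The cases $k<m$ exceed that bound by a power. They raise the known growth exponent in the Laplace eigenvalue when $3\leqslant n<2m$, and they give power growth on split orthogonal groups. The forms are detected by periods over totally geodesic submanifolds and counted through their theta lifts to $\Mp_{2k}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

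Most eigenfunctions on a compact locally symmetric space of non-compact type are expected to have small sup norm. On congruence quotients there can be sparse families which grow like a power of the eigenvalue. One would like to know where in the spectrum these families occur, and how fast they grow.

We study this question for the space $\HH^{n,m}$ of negative definite $m$-planes in $\R^{n,m}$, where $n\geqslant m\geqslant1$. It has rank $m$ and dimension $nm$. Brumley and Marshall \cite{BM} showed that its compact congruence quotients carry Hecke--Maass forms whose sup norm is at least the square root of a ratio of two Plancherel densities, divided by a power of a logarithm. They assume that $n>m$, that $n+m$ is even, and that the spectral parameter is far from all root hyperplanes.

Theorem \ref{thm:main} below removes the logarithm and the last two assumptions. It also shows that their ratio is not the true order of magnitude throughout the spectrum. As soon as one coordinate of the spectral parameter is bounded, there are forms which are larger by a power. These forms exist even when $n=m$. For $n=m+2$ they raise the growth exponent from $m/2$ to $\frac12\lfloor (m+1)^2/4\rfloor$.

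The proof uses the counting method of Rudnick and Sarnak \cite{RS}, which was carried to higher rank in \cite{BM}. Those papers average a form over finitely many points. We average it over a totally geodesic cycle modelled on $\HH^{n,m-k}$, where $k\leqslant m$ is at our disposal. There are three steps:
\begin{enumerate}[label=(\alph*)]
\item\label{stepa} the squares of these periods, summed over a spectral window, have the size of the Plancherel density of $\HH^{n,k}$;
\item\label{stepb} a form with non-zero period has a non-zero cuspidal theta lift to the metaplectic group $\Mp_{2k}$;
\item\label{stepc} the number of such lifts is at most a constant times the Plancherel density of the Siegel space $\mathcal H^k$.
\end{enumerate}
Dividing \ref{stepa} by \ref{stepc} produces a large period, and so a large value.

\section{Main results}

\subsection{Statement of main theorem}

Let $F$ be a totally real number field with a fixed real place $v_0$. Let $V$ be an anisotropic quadratic space over $F$ of dimension $d=n+m$, which has signature $(n,m)$ at $v_0$ and is positive definite at the other real places. Put $\bG=\Oo(V)$. For a compact open subgroup $K_f\subset\bG(\A_f)$ and a maximal compact subgroup $K_\infty\subset \bG(F_\infty)$, the space
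\[
Y=\bG(F)\backslash\bG(\A)/K_fK_\infty
\]
is a finite union of compact quotients of $\HH^{n,m}$.

A \emph{Maass form} on $Y$ is a joint eigenfunction of the $\Oo(n,m)$-invariant differential operators. It has a spectral parameter in $\C^m$, defined up to permutations and sign changes, the tempered parameters being those in $i\R^m$. We call it a \emph{Hecke--Maass form} if it generates an irreducible representation of $\bG(\A)$. Implied constants may depend on $Y$, but never on the spectral parameter.

\begin{theorem}\label{thm:main}
Let $n\geqslant m\geqslant k\geqslant1$ with $k<n$. For every $\nu=(\nu_1,\dots,\nu_k,0,\dots,0)\in i\R^m$ there is an $L^2$-normalized Hecke--Maass form $f$ on $Y$, with spectral parameter $\nu+O(1)$, such that
\begin{equation}\label{eq:main}
\|f\|_\infty\gg\prod_{i=1}^k(1+|\nu_i|)^{(n-k-1)/2}.
\end{equation}
\end{theorem}

We deduce this from a statement about periods. Fix a $k$-dimensional $F$-subspace $U\subset V$ which is negative definite at $v_0$. Let $\bH=\Oo(U^\perp)$, and put
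\[
\sP(f)=\int_{\bH(F)\backslash\bH(\A)}f(h)\,dh,
\]
where $dh$ is the invariant probability measure. Thus $|\sP(f)|\leqslant\|f\|_\infty$.

\begin{theorem}\label{thm:period}
Let $n,m,k$ be as in Theorem \ref{thm:main}. There is $Q=Q(Y,U)$ with the following property. If $\nu\in i\R^k$ and $\min_i|\nu_i|>Q$, then some $L^2$-normalized Hecke--Maass form $f$ on $Y$ has spectral parameter
\[
(\lambda_1,\dots,\lambda_k,\tfrac d2-k-1,\dots,\tfrac d2-m),\qquad\|\lambda-\nu\|\leqslant Q,
\]
and satisfies $|\sP(f)|\gg\prod_{i=1}^k|\nu_i|^{(n-k-1)/2}$.
\end{theorem}

\begin{remark}
For $k<m$ these forms are non-tempered at $v_0$. If $n=m$, the last coordinate of the parameter is $0$. Then $f$ is killed by the square of the Pfaffian operator, and so by the Pfaffian itself. Hence $f$ is also a Maass form for the connected group.
\end{remark}

\subsection{Explicating the lower bound}

For $\lambda\in\C^k$ define
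\begin{align*}
\beta'(\lambda)&=\prod_i(1+|\lambda_i|)\prod_{i<j}(1+|\lambda_i-\lambda_j|)(1+|\lambda_i+\lambda_j|),\\
\beta(\lambda)&=\beta'(\lambda)\prod_i(1+|\lambda_i|)^{n-k-1}.
\end{align*}
These are the usual majorants of the Plancherel densities of $\mathcal H^k$ and $\HH^{n,k}$, respectively, and the right side of \eqref{eq:main} is $(\beta/\beta')^{1/2}$. For $k=m$ this is the bound of \cite[Theorem 2.1]{BM} without the factor $(\log(3+\|\nu\|))^{-m[F:\Q]/2}$, now valid for every $\nu$ and either parity. For $k<m$ it is larger than the bound for $k=m$, at the same point $\nu$, by the factor $\prod_{i\leqslant k}(1+|\nu_i|)^{(m-k)/2}$.

To pass to the Laplace eigenvalue, let $n\geqslant3$ and put
\[
e(n,m)=\max_{1\leqslant k\leqslant m}\frac{k(n-k-1)}2=
\begin{cases}
\frac12m(n-m-1),&n\geqslant2m,\\[2pt]
\frac12\lfloor(n-1)^2/4\rfloor,&n\leqslant2m.
\end{cases}
\]
This is strictly larger than $m(n-m-1)/2$ when $n<2m$.

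\begin{cor}\label{cor:laplace}
Let $1\leqslant k\leqslant\min(m,n-2)$. For every large $T$ there is an $L^2$-normalized Hecke--Maass form $f$ on $Y$, with Laplace eigenvalue $(T+O(1))^2$, such that
\[
\|f\|_p\gg_p T^{k(n-k-1)/2-nk/p}\qquad(2\leqslant p\leqslant\infty).
\]
In particular, if $n\geqslant3$ there are forms with $\|f\|_\infty\gg T^{e(n,m)}$, and there is power growth of $L^p$ norms for every $p>2n/(n-2)$.
\end{cor}

Once odd $d$ is allowed, the arithmetic hypotheses can be dropped in higher rank.

\begin{cor}\label{cor:all}
Let $n>m\geqslant2$ with $n+m$ odd. Then Theorem \ref{thm:main}, with Maass forms in place of Hecke--Maass forms, holds on $\Gamma\backslash\HH^{n,m}$ for every discrete cocompact group of isometries $\Gamma$.
\end{cor}

\subsection{Relation to literature}

The first examples of power growth are those of Rudnick and Sarnak \cite{RS}, with $(n,m)=(3,1)$ and exponent $1/2$. Mili\'cevi\'c \cite{Mi} treated arithmetic $3$-manifolds by amplification, and Donnelly \cite{Do2} obtained the exponent $(n-4)/2$ for $m=1$ and $n\geqslant5$. The closest work is \cite{BM}, whose bounds are the best that we know of in the spectral aspect. The removal of its parity condition in rank one is anticipated in \cite[\S1]{MNP}. Menes \cite{Me} studies the same spaces in the volume aspect.

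In \cite{BM0}, Brumley and Marshall prove power growth with an ineffective exponent for a large class of groups which are not split at $v_0$, and they suggest that this hypothesis should be necessary. Corollary \ref{cor:laplace} applies to the split groups $\Oo(m+1,m)$, $m\geqslant2$, and $\Oo(m,m)$, $m\geqslant3$. That expectation must therefore exclude singular non-tempered forms. Large values of degenerate Eisenstein series on the split group $\mathrm{GL}_N$ were found earlier by Blomer \cite{Bl}.

It is classical that periods over our cycles occur as Fourier coefficients of theta lifts; see \cite{KM} for the cohomological theory. The new points here are the use of $k<m$ in the counting argument, the uniform mean square estimate which this requires, and a count of the lifts with no logarithmic loss.

\subsection{Relation to purity conjecture}

Sarnak \cite{Sa} conjectures that sup norm exponents are half-integers for forms whose parameters stay in a closed cone away from the walls. In \cite[\S2.4]{BM} it is proposed that growth rates in general are comparisons of spectral densities. Our lower bounds have both features. Note, however, that for $k<m$ the numerator is the density of $\HH^{n,k}$, and not of the space on which $f$ lives. We prove no upper bound for $\|f\|_\infty$, and we do not claim that $e(n,m)$ is the largest exponent that occurs.

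\subsection{Outline of the paper}

Sections \ref{sec:notation}--\ref{sec:test} contain the archimedean analysis. Step \ref{stepc} is carried out in Section \ref{sec:count}, Step \ref{stepa} in Section \ref{sec:mean}, and Step \ref{stepb} in Sections \ref{sec:theta} and \ref{sec:relation}. Section \ref{sec:proof} combines them.

\section{Notation}\label{sec:notation}

Let $G=\bG(F_{v_0})=\Oo(n,m)$. Choose a base point $o\in\HH^{n,m}$ containing $U_{v_0}$. We may take its stabilizer $K=\Oo(n)\times\Oo(m)$ as the component of $K_\infty$ at $v_0$. Let $H=\Oo(n,m-k)\times\Oo(k)$ be the stabilizer of $U_{v_0}$ in $G$.

Write $W_j$ for the group of signed permutations of $j$ coordinates, and $W=W_k$. For $\lambda,\nu\in\C^k$ put $\dist(\lambda,\nu)=\min_{w\in W}\|w\lambda-\nu\|$. We write $\lambda=\re\lambda+\im\lambda$ with $\im\lambda\in i\R^k$. For some $N$ we have
\begin{equation}\label{eq:slow}
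\beta(\lambda)\ll\beta(\nu)(1+\dist(\lambda,\nu))^N,\qquad
\beta'(\lambda)\ll\beta'(\nu)(1+\dist(\lambda,\nu))^N.
\end{equation}

Let $\ell=\lfloor d/2\rfloor$, and let $\cZ$ be the algebra of $G$-invariants in the complex enveloping algebra of $\mathfrak g=\mathfrak{so}(n,m)$. We identify $\cZ$ with the $W_\ell$-invariant polynomials on $\C^\ell$ by the Harish-Chandra isomorphism. For $0\leqslant j\leqslant m$ put
\[
\varrho_j=(\tfrac d2-j-1,\tfrac d2-j-2,\dots,\tfrac d2-\ell)\in\R^{\ell-j}.
\]
An irreducible spherical representation of $G$ is determined by its spectral parameter $\mu\in\C^m/W_m$, and has infinitesimal character $(\mu,\varrho_m)$ \cite[Lemma 7.1, Proposition 7.2]{BM}. If it is unitary then $\|\re\mu\|\leqslant C_0$, with $C_0$ depending only on $G$ \cite[Ch.~IV, Theorem 8.1]{He}.

For $z\in\cZ$ and $\lambda\in\C^j$ put $z_j(\lambda)=z(\lambda,\varrho_j)$. Considering even power sums shows that $z\mapsto z_j$ maps $\cZ$ onto the $W_j$-invariant polynomials. Let $I_j$ be its kernel. An infinitesimal character therefore has the form $(\lambda,\varrho_j)$ if and only if it vanishes on $I_j$, and then $\lambda\in\C^j/W_j$ is unique. In particular, a Maass form with infinitesimal character $(\lambda,\varrho_k)$ has the spectral parameter displayed in Theorem \ref{thm:period}.

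\section{Inversion formulae}

\subsection{Hypergeometric functions}

Let $\epsilon_1,\dots,\epsilon_k$ be the coordinate functions on $\R^k$. Give the positive roots $\epsilon_i$, $2\epsilon_i$ and $\epsilon_i\pm\epsilon_j$ ($i<j$) of $BC_k$ the multiplicities $m_\alpha=n-m$, $m-k$ and $1$. These are non-negative, and $\frac12\sum m_\alpha\alpha$ equals $\rho=(\frac d2-1,\dots,\frac d2-k)$. Put
\[
J(t)=\prod_{\alpha>0}|\sinh\alpha(t)|^{m_\alpha},\qquad L=J^{-1}\sum_i\partial_i\circ J\circ\partial_i.
\]
We consider differential operators on the chamber $t_1>\dots>t_k>0$ which have an expansion
\begin{equation}\label{eq:expansion}
\sum_\gamma e^{-\gamma(t)}p_\gamma(\partial),
\end{equation}
where $\gamma$ runs over the non-negative integer combinations of positive roots and the $p_\gamma$ are polynomials. We call $p_0$ the leading term.

We use the following results of Heckman and Opdam \cite[Part I]{HS}, \cite{Op}. For each $W$-invariant polynomial $p$ there is a $W$-invariant operator $D_p$ which commutes with $L$ and has an expansion \eqref{eq:expansion} with leading term $p(\xi+\rho)$. For each $\lambda\in\C^k$, the $W$-invariant real analytic solutions on $\R^k$ of the system $D_p\Phi=p(\lambda)\Phi$ are the multiples of one function $\Phi_\lambda$, with $\Phi_\lambda(0)=1$.

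For a $W$-invariant function $\eta$ on $\R^k$ put
\[
\widehat\eta(\lambda)=\int\eta\,\Phi_\lambda\,J\,dt,\qquad\|\eta\|^2=\int|\eta|^2J\,dt.
\]
Say that a function on $\C^k$ has \emph{type $\varepsilon$} if it is the Fourier--Laplace transform of a smooth function supported in the ball of radius $\varepsilon$. By \cite[Theorems 8.6 and 9.13]{Op}, every $W$-invariant function of type $\varepsilon$ equals $\widehat\eta$ for a smooth $W$-invariant $\eta$ supported in $[-\varepsilon,\varepsilon]^k$, and
\begin{equation}\label{eq:planch}
\|\eta\|^2=\int_{i\R^k}|\widehat\eta(\lambda)|^2|\mathbf c(\lambda)|^{-2}\,d\lambda.
\end{equation}
Here $\mathbf c(\lambda)$ is a non-zero constant multiple of
\[
\prod_i\frac{2^{-\lambda_i}\Gamma(\lambda_i)}{\Gamma(\frac{\lambda_i}2+\frac{n-m}4+\frac12)\,\Gamma(\frac{\lambda_i}2+\frac{n-m}4+\frac{m-k}2)}
\prod_{i<j}\prod_\pm\frac{\Gamma(\frac{\lambda_i\pm\lambda_j}2)}{\Gamma(\frac{\lambda_i\pm\lambda_j+1}2)}.
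\]
By Stirling's formula, $|\mathbf c(\lambda)|^{-2}\ll\beta(\lambda)$ on $i\R^k$, and the reverse inequality holds at any fixed distance from the walls. Hence
\begin{equation}\label{eq:ball}
\int_{\lambda\in i\R^k,\ \|\lambda-\nu\|\leqslant1}|\mathbf c(\lambda)|^{-2}\,d\lambda\asymp\beta(\nu)\qquad(\nu\in i\R^k).
\end{equation}

\subsection{Spherical functions on $H\backslash G$}

Choose an orthonormal basis $e_1^-,\dots,e_k^-$ of $U_{v_0}$, and orthonormal vectors $e_1^+,\dots,e_k^+$ in $o^\perp$. For $t\in\R^k$ let $a_t\in G$ be the product of the hyperbolic rotations by $t_i$ in the planes $\langle e_i^+,e_i^-\rangle$. Let $\mathfrak a_k$ be the Lie algebra of this group.

The pair $(G,H)$ is symmetric, with Cartan subspace $\mathfrak a_k$. The positive roots of $\mathfrak a_k$ in $\mathfrak g$ are $\epsilon_i\pm\epsilon_j$ and $\epsilon_i$, of multiplicities $1$ and $d-2k$. The product of the involutions defining $H$ and $K$ has fixed algebra $\mathfrak{so}(n,k)\oplus\mathfrak{so}(m-k)$, in which these roots have multiplicities $1$ and $n-k$. The polar decomposition \cite[Part II]{HS} therefore reads as follows. Every $g\in G$ lies in $Ha_tK$ for a unique $t\in\R^k/W$, and the invariant measure on $H\backslash G$ has radial density
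\[
\prod_i|\sinh t_i|^{n-k}(\cosh t_i)^{m-k}\prod_{i<j}|\sinh(t_i-t_j)\sinh(t_i+t_j)|,
\]
which is a constant multiple of $J(t)$. The radial part of the Casimir operator is $L$.

\begin{lemma}\label{lem:spherical}
Let $u\neq0$ be a smooth function on $H\backslash G/K$ which is an eigenfunction of $\cZ$. Then its infinitesimal character is $(\lambda,\varrho_k)$ for some $\lambda\in\C^k$, and $u(a_t)=u(1)\Phi_\lambda(t)$.
\end{lemma}

\begin{proof}
Each $z\in\cZ$ acts on functions on $H\backslash G/K$ through a radial component $\operatorname{rad}(z)$, which has an expansion \eqref{eq:expansion}. Its leading term is obtained by projecting $z$ to the enveloping algebra of the centralizer of $\mathfrak a_k$; see \cite{vdB}. This centralizer is $\mathfrak a_k\oplus\mathfrak{so}(n-k,m-k)$. The second summand lies in the Lie algebra of $H$, so it acts trivially, that is, with infinitesimal character $\varrho_k$. The leading term is therefore $z(\xi+\rho,\varrho_k)=z_k(\xi+\rho)$.

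Thus $D=\operatorname{rad}(z)-D_{z_k}$ commutes with $L$ and has leading term zero. Suppose that $D\neq0$, and let $\gamma\neq0$ be minimal with $p_\gamma\neq0$ in its expansion. The coefficient of $e^{-\gamma}$ in $[L,D]$ is $(L_0(\xi-\gamma)-L_0(\xi))p_\gamma(\xi)$, where $L_0(\xi)=\xi\cdot\xi+2\rho\cdot\xi$. This is non-zero, a contradiction. So $\operatorname{rad}(z)=D_{z_k}$.

It follows that $I_k$ kills $u$, which gives the first assertion. The function $u$ is real analytic, being a Laplace eigenfunction on $G/K$. Hence $u(a_t)$ is a $W$-invariant analytic solution of the system defining $\Phi_\lambda$.
\end{proof}

\subsection{The $\tau$-spherical inversion formula}\label{sec:tau}

Let $\Mp_{2k}(\R)=N'A'K'$ be the Iwasawa decomposition. Here $K'$ is the connected double cover of $\mathrm U(k)$, and we identify the Lie algebra of $A'$ with $\R^k$ by $X\mapsto\operatorname{diag}(X,-X)$. Write $g\in N'\exp(\mathsf H(g))\mathsf k(g)$, and let $\rho'=(k,\dots,1)$. Put $|g|=\|X\|$ for $g\in K'\exp(X)K'$. For a character $\tau$ of $K'$, the $\tau$-spherical function is
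\begin{equation}\label{eq:sph}
\varphi_\lambda(g)=\int_{K'}e^{(\lambda+\rho')\cdot\mathsf H(lg)}\,\tau(l^{-1}\mathsf k(lg))\,dl.
\end{equation}

Let $\kappa\in C_c^\infty(\Mp_{2k}(\R))$ transform by $\tau^{-1}$ on both sides, and put $\widehat\kappa(\lambda)=\int\kappa\varphi_\lambda$. Write $R$ for right translation. If $\phi$ transforms by $\tau$ on the right and has infinitesimal character $\lambda$, then $R(\kappa)\phi=\widehat\kappa(\lambda)\phi$. The transform takes convolutions to products, and it takes $\kappa^*(g)=\overline{\kappa(g^{-1})}$ to $\overline{\widehat\kappa(-\overline\lambda)}$.

By Shimeno \cite[Theorems 6.5 and 6.7]{Sh}, every $W$-invariant function of type $\varepsilon$ is the transform of some $\kappa$ supported in $|g|\leqslant\varepsilon$, and
\begin{equation}\label{eq:inversion}
\kappa(g)=\int\widehat\kappa(\lambda)\varphi_\lambda(g^{-1})\,d\mu_\tau(\lambda).
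\end{equation}
These results are proved on the universal cover, so half-integral weights are included. The measure $\mu_\tau$ is a finite sum of measures on sets $\xi+i\mathfrak b$, with $\xi\in\R^k$ and $\mathfrak b$ a subspace of $\R^k$. Their densities are $O_\tau(\beta'(\lambda))$ by \cite[Lemma 5.8]{BM}. So $\re\lambda$ is bounded on the support of $\mu_\tau$, and
\begin{equation}\label{eq:mu}
|\mu_\tau|\big(\{\lambda:\|\im\lambda-\nu\|\leqslant1\}\big)\ll_\tau\beta'(\nu)\qquad(\nu\in i\R^k).
\end{equation}

\section{Test functions}\label{sec:test}

We use the same spectral cutoff on both groups. Its construction is taken from \cite[\S5.3]{BM}.

\begin{lemma}\label{lem:h}
Let $C,\varepsilon>0$. There are $W$-invariant functions $h_\nu$ of type $\varepsilon$, indexed by $\nu\in i\R^k$, such that
\begin{enumerate}
\item $|h_\nu(\lambda)|\geqslant\frac12$ if $\dist(\lambda,\nu)\leqslant C$;
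\item $h_\nu(\lambda)\ll_A(1+\dist(\lambda,\nu))^{-A}$ for every $A$, uniformly in $\nu$ and for $\re\lambda$ in a bounded set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\varepsilon'\leqslant\varepsilon$. Let $g\geqslant0$ be an even smooth function of integral $1$, supported in the ball of radius $\varepsilon'/2$. Let $h$ be the Fourier--Laplace transform of $g*g$, and put $h_\nu(\lambda)=\sum_{w\in W}h(w\lambda-\nu)$. Then (2) is the Paley--Wiener estimate.

Put $\theta=e^{C\varepsilon'}-1$. We have $|h(\lambda)-1|\leqslant\theta$ if $\|\lambda\|\leqslant C$, and $|h(\lambda)-h(\im\lambda)|\leqslant\theta$ if $\|\re\lambda\|\leqslant C$. Moreover $h\geqslant0$ on $i\R^k$. Hence $\re h_\nu(\lambda)\geqslant1-|W|\theta$ in the range of (1), and it suffices to take $\varepsilon'$ small.
\end{proof}

The next lemma gives decay of $\varphi_\lambda$. For trivial $\tau$ it is known with exponent $1/2$ \cite{BP,MT}. Any positive exponent will do for us.

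\begin{lemma}\label{lem:decay}
There is $0<\sigma\leqslant1$ such that $\varphi_\lambda(g)\ll_\tau(1+\|\lambda\|\,|g|)^{-\sigma}$ for $|g|\leqslant1$ and $\re\lambda$ in a bounded set.
\end{lemma}

\begin{proof}
We may take $g=\exp(rX)$ and $\im\lambda=is\xi$, where $0\leqslant r\leqslant1$, $s\geqslant0$, and $X,\xi$ are unit vectors. Then \eqref{eq:sph} is the integral of $e^{irs\Psi(l)}$ against an amplitude which is bounded in $C^1(K')$, where
\[
\Psi(l)=r^{-1}\,\xi\cdot\mathsf H(l\exp(rX)).
\]
Since $\mathsf H$ vanishes on $K'$, the function $\Psi$ is real analytic in $(l,r,X,\xi)$, including at $r=0$.

If $l$ represents $w\in W$ then $\Psi(l)=\xi\cdot wX$. These values are not all zero, since $WX$ spans $\R^k$, and they change sign under $w\mapsto-w$. So $\Psi$ is non-constant on the connected group $K'$ for every $(r,X,\xi)$. By analyticity, at every point some derivative of $\Psi$ in $l$ of positive order is non-zero. By compactness, we may cover the set of all $(l,r,X,\xi)$ by finitely many open sets, on each of which one such derivative, of order at most $N$ say, is bounded away from zero. A partition of unity and van der Corput's lemma \cite[Ch.~VIII, Proposition 5]{St} bound the integral by $O((1+rs)^{-1/N})$.
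\end{proof}

\begin{lemma}\label{lem:kernel}
Let $Q>0$ and $\nu\in i\R^k$. There is $\kappa_0$ as in Section \ref{sec:tau} such that $|\widehat\kappa_0(\lambda)|\geqslant\frac12$ for $\dist(\lambda,\nu)\leqslant Q$, and such that $\kappa=\kappa_0*\kappa_0^*$ is supported in $|g|\leqslant1$ and satisfies
\[
\kappa(g)\ll_{Q,\tau}\beta'(\nu)(1+\|\nu\|\,|g|)^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Take $\widehat\kappa_0=h_\nu$, with $C=Q$ and $\varepsilon=\frac12$. Then $\widehat\kappa(\lambda)\ll_A(1+\dist(\lambda,\nu))^{-A}$ on the support of $\mu_\tau$. For $|g|\leqslant1$ we have
\[
1+\|\nu\|\,|g|\leqslant(1+\|\lambda\|\,|g|)(1+\dist(\lambda,\nu)).
\]
Insert these bounds and Lemma \ref{lem:decay} in \eqref{eq:inversion}, and sum over unit balls using \eqref{eq:mu} and \eqref{eq:slow}.
\end{proof}

\section{Upper bounds on the hypercuspidal spectrum}\label{sec:count}

Let $\Mp_{2k}(\A)$ be the metaplectic double cover of $\Sp_{2k}(\A)$. It splits over $\Sp_{2k}(F)$, and over the group of matrices $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b$ symmetric. The elements $u(b)=n(\operatorname{diag}(b,0,\dots,0))$ form the root group of the highest root. Following Piatetski-Shapiro's terminology, we call an automorphic form $\phi$ \emph{hypercuspidal} if
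\[
\int_{F\backslash\A}\phi(u(b)g)\,db=0\qquad\text{for all }g\in\Mp_{2k}(\A).
\]
This root group is central in the unipotent radical of every proper standard parabolic subgroup, so hypercuspidal forms are cuspidal.

Fix a compact open subgroup $K_f'\subset\Mp_{2k}(\A_f)$, a character $\tau_v$ of $K'$ for each real place $v$, and an infinitesimal character for each real $v\neq v_0$.

\begin{prop}\label{prop:count}
Let $Q>0$, and let $\nu\in i\R^k$ with $\|\nu\|\geqslant2$. Let $\phi_1,\dots,\phi_M$ be orthonormal hypercuspidal forms with the fixed level, weights and infinitesimal characters. Suppose that each $\phi_j$ has an infinitesimal character $\lambda^{(j)}$ at $v_0$ with $\dist(\lambda^{(j)},\nu)\leqslant Q$. Then $M\ll_Q\beta'(\nu)$.
\end{prop}

As in \cite{Mil} and \cite[\S6]{BM}, we integrate a pre-trace inequality over a truncated Siegel set. The logarithm in \cite{BM} comes from bounding each term of the kernel by its maximum. We shall see that only a small proportion of the terms can be that large.

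\subsection{Siegel sets}

Let $G'=\prod_{v\mid\infty}\Mp_{2k}(\R)$. By strong approximation we may view the $\phi_j$ as orthonormal functions on $\Gamma'\backslash G'$, where the lattice $\Gamma'$ maps with finite kernel onto a congruence subgroup $\Gamma\subset\Sp_{2k}(F)$. The absolute values of all functions below descend to $\Sp_{2k}(F_\infty)$.

By reduction theory \cite{Bo}, $\Sp_{2k}(F_\infty)=\Gamma\,\Xi\,\gS$ for a finite set $\Xi\subset\Sp_{2k}(F)$ and a Siegel set $\gS$. The elements of $\gS$ are the products $x=pal$. Here $p$ lies in a compact subset of the norm one part of the Borel subgroup, $l$ lies in the maximal compact subgroup, and
\[
a=\operatorname{diag}(a_1,\dots,a_k,a_1^{-1},\dots,a_k^{-1}),\qquad a_i/a_{i+1}\geqslant c,\quad a_k\geqslant c,
\]
with $c>0$ fixed and the $a_i\in\R_{>0}$ embedded diagonally in $F_\infty$. Haar measure is $\Delta(a)^{-1}dp\,da\,dl$, where $\Delta$ is the modulus character and $da=\prod da_i/a_i$. For any Siegel set $\gS$ and $\xi\in\Xi$, the map $\xi\gS\to\Gamma\backslash\Sp_{2k}(F_\infty)$ has fibres of bounded size.

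Put $\Gamma_\xi=\xi^{-1}\Gamma\xi$. For any compact set $B$ we have \cite[Lemma 6.2]{BM}
\begin{equation}\label{eq:lattice}
\#\{\gamma\in\Gamma_\xi:x^{-1}\gamma x\in B\}\ll_B\Delta(a)\qquad(x\in\gS).
\end{equation}
Since the Borel subgroup normalizes the highest root group,
\begin{equation}\label{eq:conj}
x^{-1}u(b)x=l^{-1}u(a_1^{-2}\chi(p)b)\,l\qquad(b\in F_\infty),
\end{equation}
where $\chi(p)$ stays in a compact subset of $F_\infty^\times$.

\subsection{Control of $L^2$ mass}

Let $\gS^{\leqslant T}$ and $\gS^{>T}$ be the parts of $\gS$ where $a_1\leqslant T$ and $a_1>T$. The following is a form of the familiar Poincar\'e inequality in a cusp; compare \cite{Do1}.

\begin{lemma}\label{lem:mass}
If $T=C\|\nu\|^{1/2}$ with $C$ large enough, then $\sum_{\xi\in\Xi}\int_{\gS^{\leqslant T}}|\phi_j(\xi x)|^2dx\gg1$ for every $j$.
\end{lemma}

\begin{proof}
Put $\phi(x)=\phi_j(\xi x)$, using any lift of $\xi$ to $G'$. This is the restriction to $G'$ of the right translate of $\phi_j$ by a fixed element of $\Mp_{2k}(\A_f)$. By hypercuspidality, $b\mapsto\phi(u(b)x)$ is therefore periodic under a fixed lattice in $F_\infty$ and has mean zero. Let $\mathcal D$ be a bounded fundamental domain for this lattice. Put $|\nabla\phi|^2=\sum|X_i\phi|^2$, where $(X_i)$ is an orthonormal basis of the Lie algebra of $G'$. The Poincar\'e inequality on the torus and \eqref{eq:conj} give, for $x$ in any fixed Siegel set,
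\[
\int_{\mathcal D}|\phi(u(b)x)|^2db\ll a_1^{-4}\int_{\mathcal D}|\nabla\phi(u(b)x)|^2db.
\]
Integrate this over $x\in u(-\mathcal D)\gS^{>T}$. The left side is then $\gg\int_{\gS^{>T}}|\phi|^2$. On the right side $u(b)x$ stays in a fixed Siegel set. Hence
\[
\int_{\gS^{>T}}|\phi|^2\ll T^{-4}\|\nabla\phi_j\|_2^2.
\]
The Casimir operator acts on $\phi_j$ by a scalar of size $O(\|\nu\|^2)$, and the weights are fixed. Integration by parts gives $\|\nabla\phi_j\|_2^2\ll\|\nu\|^2$. So the mass of $\phi_j$ on the sets $\xi\gS^{>T}$ is $O(C^{-4})$, and the lemma follows.
\end{proof}

\subsection{Elements of small displacement}

Let $d_0(x,y)=|(x^{-1}y)_{v_0}|$. This is the distance between the images of $x$ and $y$ in the Siegel space at $v_0$.

\begin{lemma}\label{lem:packing}
Let $B$ be compact, $0<\delta\leqslant1$ and $x\in\gS$. The set
\[
\mathcal S=\{\gamma\in\Gamma_\xi:x^{-1}\gamma x\in B,\ d_0(x,\gamma x)\leqslant\delta\}
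\]
has $O_B\big((a_1^{-2}+\delta)\Delta(a)\big)$ elements.
\end{lemma}

\begin{proof}
Fix an integer $r\geqslant1$ with $u(r\Z)\subset\Gamma_\xi$. For integers $b$ with $|b|\leqslant a_1^2$, formula \eqref{eq:conj} shows that $x^{-1}u(b)x$ lies in a fixed compact set $B'$, and that $d_0(x,u(b)x)\geqslant c'|b|a_1^{-2}$ with $c'>0$ fixed.

Let $s$ be the least multiple of $r$ exceeding $2\delta a_1^2/c'$. Consider the elements $u(js)$ with $0\leqslant js\leqslant a_1^2$, of which there are at least $a_1^2/s$. The points $u(js)x$ are at mutual $d_0$-distance greater than $2\delta$, whereas $u(js)\gamma x$ is within $\delta$ of $u(js)x$ for $\gamma\in\mathcal S$. The sets $u(js)\mathcal S$ are therefore disjoint. All of them lie in $\{\gamma\in\Gamma_\xi:x^{-1}\gamma x\in B'B\}$. Now \eqref{eq:lattice} gives $\#\mathcal S\ll sa_1^{-2}\Delta(a)$, and $s\ll1+\delta a_1^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}

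At $v_0$ take the function $\kappa_0$ of Lemma \ref{lem:kernel}. At each other real place take a fixed test function whose transform is non-zero at the prescribed infinitesimal character. Their product $\kappa_\infty$ acts on each $\phi_j$ by a scalar bounded away from zero. Bessel's inequality, applied to the function $g\mapsto\sum_{\gamma\in\Gamma'}\kappa_\infty((\xi x)^{-1}\gamma g)$, gives
\[
\sum_j|\phi_j(\xi x)|^2\ll\sum_{\gamma\in\Gamma_\xi}|(\kappa_\infty*\kappa_\infty^*)(x^{-1}\gamma x)|.
\]
Put $\delta=\|\nu\|^{-1/2}$. We bound each term by Lemma \ref{lem:kernel}. We count the terms with $d_0(x,\gamma x)\leqslant\delta$ by Lemma \ref{lem:packing}, and the others by \eqref{eq:lattice}. This yields
\[
\sum_j|\phi_j(\xi x)|^2\ll\beta'(\nu)\Delta(a)\big(a_1^{-2}+\|\nu\|^{-\sigma/2}\big)\qquad(x\in\gS).
\]
Integrating over $\gS^{\leqslant T}$ and using Lemma \ref{lem:mass}, we obtain
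\[
M\ll\beta'(\nu)\int_{a_1\leqslant T}\big(a_1^{-2}+\|\nu\|^{-\sigma/2}\big)\,da.
\]
The $k$ coordinates $a_1/a_2,\dots,a_{k-1}/a_k,a_k$ are bounded below, and their product is $a_1$. So the integral is $O(1+\|\nu\|^{-\sigma/2}(\log T)^k)=O(1)$. \qed

\section{Mean square estimates for orthogonal periods}\label{sec:mean}

Fix a basis $y_0\in V(F)^k$ of $U$. Its stabilizer in $\bG$ is $\bH$. For $y=g^{-1}y_0$ with $g\in Ha_tK$, write $t(y)=t\in\R^k/W$. This depends only on the span of $y$.

\subsection{Poincar\'e series}

\begin{lemma}\label{lem:omega}
There is a $K_f$-invariant compact open set $\Omega\subset V(\A_f)^k$ such that
\[
\{g\in\bG(\A_f):g^{-1}y_0\in\Omega\}=\bH(\A_f)K_f.
\]
\end{lemma}

\begin{proof}
Fix a lattice $\mathcal L\subset V$. Choose a finite set $S$ of finite places such that $K_f=K_S\times\prod_{v\notin S}\Oo(\mathcal L_v)$. Enlarge it so that each $v\notin S$ is odd, $\mathcal L_v$ is unimodular, and $y_0$ spans a unimodular sublattice of $\mathcal L_v$. For such $v$, Witt's theorem for unimodular lattices gives $\mathcal L_v^k\cap\bG(F_v)y_0=\Oo(\mathcal L_v)y_0$.

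The orbit map is a submersion, so the compact set $K_Sy_0$ is open in $\bG(F_S)y_0$. It is therefore the intersection of $\bG(F_S)y_0$ with a compact open set $\Omega_S\subset V(F_S)^k$. Take $\Omega=K_S\Omega_S\times\prod_{v\notin S}\mathcal L_v^k$.
\end{proof}

For a continuous $W$-invariant function $\eta$ with $\int|\eta|J\,dt<\infty$, define a function on $Y$ by
\[
E_\eta(g)=\sum_{y\in\bG(F)y_0}\mathbf 1_\Omega(g_f^{-1}y)\,\eta\big(t(g_{v_0}^{-1}y)\big).
\]

\begin{lemma}\label{lem:unfold}
Let $f$ be a Maass form on $Y$. If $\sP(f)=0$ then $\int_YE_\eta f=0$. If $\sP(f)\neq0$, then $f$ has infinitesimal character $(\lambda_f,\varrho_k)$ for some $\lambda_f\in\C^k/W$, the function $\Phi_{\lambda_f}$ is bounded, and
\[
\int_YE_\eta f=c_1\,\widehat\eta(\lambda_f)\,\sP(f).
\]
The constant $c_1>0$ is independent of $f$ and $\eta$.
\end{lemma}

\begin{proof}
For $g\in G$ put $u_f(g)=\int_{\Oo(k)}\sP(R(lg)f)\,dl$, where $\Oo(k)=\Oo(U_{v_0})\subset K$ carries its probability measure. This is a bounded function on $H\backslash G/K$ with the infinitesimal character of $f$, and $u_f(1)=\sP(f)$. Unfolding and using Lemma \ref{lem:omega}, we find
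\begin{align}
\int_YE_\eta f&=\int_{\bH(\A)\backslash\bG(\A)}\mathbf 1_\Omega(g_f^{-1}y_0)\,\eta\big(t(g_{v_0}^{-1}y_0)\big)\,\sP(R(g)f)\,dg\notag\\
&=c_1\int_{\R^k}\eta(t)u_f(a_t)J(t)\,dt.\label{eq:unfold}
\end{align}
All integrals converge absolutely. Now apply Lemma \ref{lem:spherical}, which shows in particular that $u_f=0$ when $u_f(1)=0$.
\end{proof}

Let $Y_0=(\bG(F)\cap K_f)\backslash\HH^{n,m}$ be the identity component of $Y$. Our cycle may intersect itself. We avoid estimating the resulting cross terms by working near a point through which only one sheet passes.

\begin{lemma}\label{lem:norm}
There is $\varepsilon>0$ such that $\int_{Y_0}|E_\eta|^2\asymp\|\eta\|^2$ for all $\eta$ supported in $\|t\|\leqslant\varepsilon$.
\end{lemma}

\begin{proof}
The terms contributing to $E_\eta$ on $Y_0$ are indexed by $\Lambda=\bG(F)y_0\cap\Omega$. This set lies in a lattice of $V(F_\infty)^k$ and is bounded at the definite places. So it has finitely many points in each bounded subset of $V_{v_0}^k$. As $Y_0$ is compact, for $\varepsilon\leqslant1$ the sum defining $E_\eta$ has $O(1)$ non-zero terms at each point of $Y_0$. Thus $|E_\eta|^2\ll E_{|\eta|^2}$ there, and \eqref{eq:unfold} with $f=1$ gives the upper bound.

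For $y\in\Lambda$ let $Z_y\simeq\HH^{n,m-k}$ be the set of negative $m$-planes containing $y$, and let $Z=Z_{y_0}=Ho$. These submanifolds form a locally finite family. Normalize the metric so that $a_to$ has distance $\|t\|$ from $o$. The term of $E_\eta$ indexed by $y$ is then supported within $\varepsilon$ of $Z_y$.

If $y$ does not span $U$, then $Z_y\cap Z$ is a proper analytic subset of the connected manifold $Z$. Choose $x_0\in Z$ lying on no such $Z_y$, and choose $\varepsilon$ so that all of them are further than $3\varepsilon$ from $x_0$. On the ball $\mathcal B$ of radius $2\varepsilon$ about $x_0$, the function $E_\eta(g)$ is a positive integer multiple of $\eta(t(g^{-1}y_0))$. The map $\mathcal B\to Y_0$ has bounded fibres, so
\[
\int_{Y_0}|E_\eta|^2\gg\int_{\R^k}|\eta(t)|^2\,\operatorname{vol}\{h\in H:ha_to\in\mathcal B\}\,J(t)\,dt.
\]
For $\|t\|\leqslant\varepsilon$, the set in braces contains every $h$ for which $ho$ is at distance less than $\varepsilon$ from $x_0$. These $h$ form a fixed non-empty open set, and the lower bound follows.
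\end{proof}

\subsection{The second moment}

Let $\{f\}$ be an orthonormal basis of $L^2(Y_0)$ consisting of Maass forms, extended by zero to $Y$. In the sums below we keep only those $f$ with $\sP(f)\neq0$.

\begin{prop}\label{prop:mean}
There is $Q\geqslant2$ such that, for all $\nu\in i\R^k$,
\[
\sum_{\dist(\lambda_f,\nu)\leqslant Q}|\sP(f)|^2\asymp\beta(\nu).
\]
\end{prop}

\begin{proof}
Recall that $\|\re\lambda_f\|\leqslant C_0$. Let $\varepsilon$ be as in Lemma \ref{lem:norm}. Take $h_\nu$ from Lemma \ref{lem:h}, of type $\varepsilon/\sqrt k$ and with $C=C_0+1$. Then $h_\nu=\widehat\eta$ for some $\eta$ supported in $\|t\|\leqslant\varepsilon$. By \eqref{eq:planch}, \eqref{eq:ball} and \eqref{eq:slow} we have $\|\eta\|^2\asymp\beta(\nu)$. Parseval's identity on $Y_0$, together with Lemmas \ref{lem:unfold} and \ref{lem:norm}, now gives
\begin{equation}\label{eq:smooth}
\sum_f|h_\nu(\lambda_f)|^2|\sP(f)|^2\asymp\beta(\nu).
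\end{equation}
By positivity it follows that, for every $\nu'\in i\R^k$,
\begin{equation}\label{eq:unit}
\sum_{\dist(\im\lambda_f,\nu')\leqslant1}|\sP(f)|^2\ll\beta(\nu').
\end{equation}
This proves the upper bound.

Next cover $i\R^k$ by unit balls with bounded overlap. By \eqref{eq:unit}, \eqref{eq:slow} and the rapid decay of $h_\nu$, the terms of \eqref{eq:smooth} with $\dist(\lambda_f,\nu)>Q$ contribute $O(Q^{-1}\beta(\nu))$. For large $Q$ the other terms therefore contribute $\gg\beta(\nu)$. Since $h_\nu(\lambda_f)\ll1$, this is the lower bound.
\end{proof}

\section{The theta correspondence}\label{sec:theta}

\subsection{The Weil representation}

Let $\psi$ be the standard character of $F\backslash\A$, so that $\psi_v(x)=e^{2\pi ix}$ at the real places. Let $\omega$ be the Weil representation of $\bG(\A)\times\Mp_{2k}(\A)$ on $\mathscr S(V(\A)^k)$, which is defined for either parity of $d$; see \cite{Ku}. Write $(y,y)$ for the Gram matrix of $y\in V^k$, and $\mathsf m(a)$ for a lift of $\operatorname{diag}(a,{}^ta^{-1})$. Then
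\begin{equation}\label{eq:weil}
\begin{gathered}
\omega(g)\alpha(y)=\alpha(g^{-1}y),\qquad
\omega(n(b))\alpha(y)=\psi\big(\tfrac12\tr b(y,y)\big)\alpha(y),\\
\omega(\mathsf m(a))\alpha(y)=c(a)\alpha(ya),\qquad c(a)\neq0.
\end{gathered}
\end{equation}

At each real place let $\alpha_v(y)=\exp(-\pi\sum_i\|y_i\|^2)$, where $\|\cdot\|^2$ is the majorant of the quadratic form attached to $K_\infty$. The product $\alpha_\infty$ is fixed by $K_\infty$. Under $K'$ it transforms by $\tau_{v_0}=\det^{(n-m)/2}$ at $v_0$, and by $\tau_v=\det^{d/2}$ at the other real places. For $\alpha=\alpha_f\otimes\alpha_\infty$ and an automorphic form $f$ on $\bG(\A)$, the theta lift
\[
\Theta(f,\alpha)(g')=\int_{\bG(F)\backslash\bG(\A)}f(g)\sum_{y\in V(F)^k}(\omega(g')\alpha)(g^{-1}y)\,dg
\]
is an automorphic form on $\Mp_{2k}(\A)$ with weights $\tau_v$.

We need two facts about the local correspondence.
\begin{enumerate}[label=(\roman*)]
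\item\label{capelli} (Przebinda \cite{Pr}.) Let $v$ be real and $0\leqslant j\leqslant m$. An $\Oo(V_v)$-invariant element $z$ of the enveloping algebra acts on $\mathscr S(V_v^j)$ as does the central element for $\mathfrak{sp}_{2j}$ with Harish-Chandra polynomial $z_j$. In particular $I_j$ kills $\mathscr S(V_{v_0}^j)$.
\item\label{howe} (Howe duality \cite{Wa,GT}.) Let $v$ be finite, and let $\pi_v'$ be an irreducible representation of $\Mp_{2k}(F_v)$. There is at most one irreducible representation $\pi_v$ of $\bG(F_v)$ for which $\pi_v^\vee\otimes\pi'_v$ is a quotient of $\omega_v$.
\end{enumerate}

\subsection{Cuspidality of the lifts}

The following is a version of Rallis's tower property \cite{Ra}. Because $V$ is anisotropic, it has a short proof and gives more than cuspidality.

\begin{lemma}\label{lem:cusp}
Let $f$ be a $K_\infty$-invariant automorphic form with infinitesimal character $(\lambda,\varrho_k)$ at $v_0$. Then $\Theta(f,\alpha)$ has infinitesimal character $\lambda$ at $v_0$, and $(\frac d2-1,\dots,\frac d2-k)$ at the other real places. If no $\lambda_i$ is real, then $\Theta(f,\alpha)$ is hypercuspidal.
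\end{lemma}

\begin{proof}
Elements of $\cZ$ are even polynomials, so each equals its formal transpose. We may therefore move them from the theta kernel to $f$, and the first assertion follows from \ref{capelli}.

By \eqref{eq:weil}, integration over $u(b)$ retains only those $y$ whose first vector has norm zero. That vector vanishes, since $V$ is anisotropic. Hence
\[
\int_{F\backslash\A}\Theta(f,\alpha)(u(b)g')\,db=\mathcal I(\alpha'),\qquad
\mathcal I(\alpha')=\int_{\bG(F)\backslash\bG(\A)}f(g)\sum_{y\in V(F)^{k-1}}\alpha'(g^{-1}y)\,dg,
\]
where $\alpha'=(\omega(g')\alpha)(0,\cdot)\in\mathscr S(V(\A)^{k-1})$.

If no $\lambda_i$ is real, then $(\lambda,\varrho_k)$ has $k$ non-real entries, so it is not $W_\ell$-conjugate to any $(\lambda',\varrho_{k-1})$. There is then some $z\in I_{k-1}$ with $z(\lambda,\varrho_k)\neq0$. By \ref{capelli}, we have $0=\mathcal I(z\alpha')=z(\lambda,\varrho_k)\,\mathcal I(\alpha')$.
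\end{proof}

\section{Period relation}\label{sec:relation}

From now on let $\alpha=\mathbf 1_\Omega\otimes\alpha_\infty$, and let $K_f'$ be a compact open subgroup fixing $\mathbf 1_\Omega$. Neither depends on the spectral parameter. As in \cite{RS}, we detect the period by a Fourier coefficient high in the cusp.

\begin{prop}\label{prop:relation}
If $f$ is a Maass form on $Y$ with $\sP(f)\neq0$, then $\Theta(f,\alpha)\neq0$.
\end{prop}

\begin{proof}
Choose $a_0\in\mathrm{GL}_k(F_{v_0})$ such that $y_0a_0$ has Gram matrix $-1$. For $s>0$ consider the Fourier coefficient
\[
\mathscr W(s)=\int\Theta(f,\alpha)\big(n(b)\,\mathsf m(s^{1/2}a_0)\big)\,\psi\big(-\tfrac12\tr b(y_0,y_0)\big)\,db,
\]
the integral being over adelic symmetric matrices modulo rational ones. By \eqref{eq:weil}, it retains those $y\in V(F)^k$ with $(y,y)=(y_0,y_0)$. By Witt's theorem these form the orbit $\bG(F)y_0$.

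At a definite place, $\alpha_v$ is a positive constant on $\bG(F_v)y_0$. At $v_0$, let $y\in Gy_0$ and $t=t(y)$. Then $ya_0$ is an orthonormal basis of a $K$-translate of $a_t^{-1}U_{v_0}$, so that
\[
\sum_i\|(ya_0)_i\|^2=\sum_i(\cosh^2t_i+\sinh^2t_i).
\]
Thus $\alpha_{v_0}(s^{1/2}ya_0)=e^{-\pi ks}\eta_s(t)$, where $\eta_s(t)=\exp(-2\pi s\sum_i\sinh^2t_i)$. By Lemma \ref{lem:unfold}, there is $c_2(s)\neq0$ such that
\[
\mathscr W(s)=c_2(s)\int_YE_{\eta_s}f=c_1c_2(s)\,\sP(f)\int\eta_s\Phi_{\lambda_f}J\,dt.
\]
As $s\to\infty$, the probability measures proportional to $\eta_sJ\,dt$ concentrate at $0$. The function $\Phi_{\lambda_f}$ is bounded and continuous, and equals $1$ there. So $\mathscr W(s)\neq0$ for large $s$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\subsection{The distinction argument}

Let $Q$ be as in Proposition \ref{prop:mean}, and let $\nu\in i\R^k$ satisfy $\min_i|\nu_i|>Q$. We have an orthogonal decomposition
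\[
L^2(Y)=\bigoplus_\pi\mathcal E_\pi,\qquad\mathcal E_\pi\simeq M_\pi\otimes\pi_f^{K_f},
\]
over the isomorphism classes of irreducible automorphic representations $\pi$ having a $K_\infty$-fixed vector. Here $M_\pi$ is the finite-dimensional multiplicity space. Let $\Pi(\nu)$ be the set of $\pi$ such that $\sP$ is non-zero on $\mathcal E_\pi$, and such that the infinitesimal character $(\lambda_\pi,\varrho_k)$ of $\pi_{v_0}$ satisfies $\dist(\lambda_\pi,\nu)\leqslant Q$.

\begin{lemma}\label{lem:few}
We have $\#\Pi(\nu)\ll\beta'(\nu)$.
\end{lemma}

\begin{proof}
For each $\pi\in\Pi(\nu)$ choose $f_\pi\in\mathcal E_\pi$ with $\sP(f_\pi)\neq0$, and put $\phi_\pi=\Theta(f_\pi,\alpha)$. This is non-zero by Proposition \ref{prop:relation}. No coordinate of $\lambda_\pi$ is real, since $\min_i|\nu_i|>Q$. By Lemma \ref{lem:cusp}, $\phi_\pi$ is a hypercuspidal form of the kind counted in Proposition \ref{prop:count}. It remains to show that the $\phi_\pi$ are pairwise orthogonal.

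Suppose that $\phi_\pi$ has non-zero projection to an irreducible cuspidal representation $\pi'$. Let $\alpha_f$ vary, and let $f$ vary among the $K_\infty$-fixed forms of type $\pi$. The projections of $\Theta(f,\alpha_f\otimes\alpha_\infty)$ to $\pi'$ then show that $\pi_v^\vee\otimes\pi_v'$ is a quotient of $\omega_v$ for every finite $v$. By \ref{howe}, $\pi'$ determines $\pi_f$. The infinitesimal character of $\pi'_{v_0}$ is $\lambda_\pi$, and this determines $\pi_{v_0}$. At the other real places $\pi_v$ is trivial. So $\pi'$ determines $\pi$, and distinct $\phi_\pi$ have no isotypic component in common.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
The forms in Proposition \ref{prop:mean} are orthonormal in $L^2(Y)$, so Bessel's inequality gives
\[
\sum_{\pi\in\Pi(\nu)}\big\|\sP|_{\mathcal E_\pi}\big\|^2\gg\beta(\nu).
\]
By Lemma \ref{lem:few}, some $\pi\in\Pi(\nu)$ satisfies
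\[
\big\|\sP|_{\mathcal E_\pi}\big\|^2\gg\beta(\nu)/\beta'(\nu)=\prod_i(1+|\nu_i|)^{n-k-1}.
\]
Bernstein's uniform admissibility theorem \cite{Be} gives $\dim\pi_f^{K_f}\ll1$. Taking an orthonormal basis of $\pi_f^{K_f}$, we find a vector $e$ such that the restriction of $\sP$ to $M_\pi\otimes e$ obeys the same lower bound. Let $f\in M_\pi\otimes e$ be a unit vector at which the norm of this restriction is attained. It is a pure tensor, so it generates an irreducible representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $1\leqslant j\leqslant k$ fix a $j$-dimensional $F$-subspace of $V$ which is negative definite at $v_0$. These exist because $V(F)$ is dense in $V_{v_0}$. Let $Q_0$ be the largest of the corresponding constants in Theorem \ref{thm:period}.

Order the coordinates so that $|\nu_1|\geqslant\dots\geqslant|\nu_k|$, and let $j$ be the number of them with $|\nu_i|>Q_0$. If $j=0$, take $f$ constant. Otherwise apply Theorem \ref{thm:period} to $(\nu_1,\dots,\nu_j)$, with $j$ in place of $k$. The resulting form has spectral parameter $\nu+O(1)$, and
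\[
\|f\|_\infty\gg\prod_{i\leqslant j}|\nu_i|^{(n-j-1)/2}\gg\prod_{i\leqslant k}(1+|\nu_i|)^{(n-k-1)/2}.\qedhere
\]
\end{proof}

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{cor:laplace}]
Apply Theorem \ref{thm:period} with $\nu=ik^{-1/2}(T,\dots,T)$. We obtain $f$ with eigenvalue $T^2+O(T)$ and $|\sP(f)|\gg T^{k(n-k-1)/2}$, which settles the case $p=\infty$.

The functional $\sP$ is a finite combination of volume measures on compact immersed totally geodesic cycles of dimension $n(m-k)$. It therefore gives mass $O(T^{-n(m-k)})$ to any ball of radius $1/T$. Elliptic regularity at scale $1/T$ bounds $|f(x)|^p$ by a constant times $T^{nm}\int_{B(x,1/T)}|f|^p$. Hence $|\sP(f)|^p\leqslant\sP(|f|^p)\ll T^{nk}\|f\|_p^p$. The last assertions follow by optimizing $k$, and by taking $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We first find large Maass forms on the component $Y_0$. Let $\min_i|\nu_i|>Q$. By Lemma \ref{lem:few}, the forms in the sum of Proposition \ref{prop:mean} have only $O(\beta'(\nu))$ distinct spectral parameters. So $\sP$ has squared norm $\gg\beta(\nu)/\beta'(\nu)$ on one joint eigenspace in $L^2(Y_0)$. This gives Theorem \ref{thm:period} for Maass forms on $Y_0$, and Theorem \ref{thm:main} follows for them as before.

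Now let $d$ be odd and $m\geqslant2$. The isometry group of $\HH^{n,m}$ is the adjoint group $\SO(n,m)$, of type $B$. The lattice $\Gamma$ is arithmetic by Margulis's theorem \cite[Ch.~IX]{Ma}. Every adjoint group of type $B$ over a number field is the special orthogonal group of a quadratic form. After scaling this form, we see that $\Gamma$ is commensurable with the integral points of $\SO(V)$, for some $F$ and $V$ as in Theorem \ref{thm:main}; here $V$ is anisotropic because $\Gamma$ is cocompact.

As $\SO(V)$ is adjoint, the commensurator of its integral points is $\SO(V)(F)$, which therefore contains $\Gamma$. So $\Gamma$ preserves a lattice in $V$. Let $K_f$ be the stabilizer of this lattice. Then $\Gamma\backslash\HH^{n,m}$ is a finite cover of $Y_0$, and we pull back the forms just found.
\end{proof}

\end{document}
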